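\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{identity}[theorem]{Identity}
\def\RR{\mathbb R}
\def\H{\mathcal H}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\cL{\mathcal L}
\def\th{\vartheta}
\def\bx{{\bf x}}
\def\sgn{\operatorname{sgn}}
\def\PV{\operatorname{PV}}

\title{The modular Hamiltonian of a ball\\ for the massive scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the vacuum modular operator of a ball for the free scalar field of any mass $m>0$, in any space dimension $d$. On each partial wave it is diagonalised by a linear differential equation whose coefficients are built from a Painlev\'e V function. The massive modular Hamiltonian, and the entropy of a wave packet, turn out to be the local expressions of Longo and Morsella plus an explicit term that is positive, bounded and non-local. For $d\geq3$, the momentum block of the Hamiltonian lies between the massless parabola and the distance from the boundary, and tends to these as $m\to0$ and $m\to\infty$.
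\end{abstract}

\section{Introduction}
This paper gives the vacuum modular Hamiltonian of a double cone for the free scalar field of mass $m>0$, in every space dimension $d\geq1$.

\smallskip\noindent
{\it Background for the massive problem.}
Let $B_R\subset\RR^d$ be the ball $r=|\bx|<R$. The modular operator of the local algebra over $B_R$ is the second quantisation of the modular operator $\Delta_R$ of the standard subspace $H(B_R)$, which is spanned by the Klein-Gordon waves with Cauchy data in $B_R$. On Cauchy data one has
\[
\log\Delta_R=2\pi\imath\begin{bmatrix}0&M\\ L&0\end{bmatrix},
\]
where $\imath$ is the complex structure. If $m=0$ and $d\ge2$, the modular flow is conformal \cite{HL}, and Longo and Morsella \cite{LM} showed that $M$ and $L$ are
\[
M_0=\frac{R^2-r^2}{2R}\,,\qquad L_0=\nabla\cdot M_0\nabla-\frac DR\,,\qquad D=\frac{d-1}2\,.
\]

For $m>0$ the conformal symmetry is lost. Figliolini and Guido \cite{FG} wrote $\Delta_R$ as a function of an operator that remained to be diagonalised. The massless generator has long been expected to be the principal part of the massive one \cite{SW,Sa}. A proof for $d=3$ was announced in the preprint \cite{BM}, but the later papers \cite{BCM,HLM} treat the description of the massive generator as open. The numerical work of Bostelmann, Cadamuro and Minz \cite{BCM} suggests that $M$ is at least close to a multiplication operator, and that it depends on the mass and on the angular momentum. Hollands, Longo and Morsella \cite{HLM} proved that $0\leq M\leq R$.

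The closest result is the recent solution of the case $d=1$ by Arias and Fondevila \cite{AF}, which builds on \cite{CH,ACHP}. They obtain the eigenvectors for an interval from an integral equation, normalise them by a Painlev\'e V function, and outline a proof of completeness. Their construction uses plane waves emitted from the two end points. To our knowledge, no solution was available for $d\geq2$.

\smallskip\noindent
{\it The formula.}
Take first $m=1$. Let $Y$ be a spherical harmonic of degree $\ell$ and put $\nu=\ell+d/2-1$. The letter $t$ denotes a variable radius, and a dot denotes $\partial_t$. For $\nu\geq\frac12$ and $s\in\RR$, the equation
\begin{equation}\label{P}
\ddot\th+\frac{\dot\th}t=\frac{4\nu^2}{t^2}\frac{\sin\th}{\cos^3\th}+4\cos\th\,\Big(\sin\th-\frac st\Big)
\end{equation}
has a unique solution with $|\th|<\pi/2$ that vanishes at $t=0$ and at $t=\infty$. The substitution $\sin\th=(y+1)/(y-1)$ turns \eqref{P} into a fifth Painlev\'e equation. Put
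\[
z=z_s(t)=\sin\th\,,\qquad U=U_s(t)=s/t-z\,,
\]
and let $F=F_s(E,t)$ be the solution of
\begin{gather}
\ddot F=VF\,,\qquad V=1-E^2+2(E+z)U+\frac{\nu^2}{t^2\cos^2\th}-\frac1{4t^2}-\frac{\dot\th^2}4\,,\label{rad}\\
F\sim N_s\,t^{\nu+1/2}\quad(t\to0)\,,\qquad N_s=\frac{2^\nu\,|\Gamma(\nu+\frac12+is)|}{\sqrt\pi\,\Gamma(2\nu+1)}\,.\label{norm}
\end{gather}
For the remaining values $\nu=-\frac12,0$, which occur only if $d\leq2$, the functions $z$ and $F$ are given by \eqref{low}.

We shall prove that the $F_s(\cdot,R)$, as functions of the energy $E$, form a complete system of generalised eigenvectors of $\log\Delta_R$ with eigenvalues $-2\pi s$ (Theorem \ref{spec}). For general $m$, replace $F_s(E,t)$ by $m^{-\nu-1/2}F_s(E/m,mt)$. The odd and even parts of this function of $E$ are the Hankel transforms of two distributions $u^t_{Y,s}$, $v^t_{Y,s}$ supported in $\bar B_t$, see \eqref{uv}. Then, as quadratic forms on $C_0^\infty(B_R)$,
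\begin{align}
M&=M_0+\frac{2m}R\sum_Y\int_0^Rt\,dt\int_0^\infty\frac{z_s(mt)}{\sinh\pi s}\,|u^t_{Y,s}\rangle\langle u^t_{Y,s}|\,ds\,,\label{M}\\
L&=L_0-m^2M_0-\frac{2m}R\sum_Y\int_0^Rt\,dt\int_0^\infty\frac{z_s(mt)}{\sinh\pi s}\,|v^t_{Y,s}\rangle\langle v^t_{Y,s}|\,ds\,.\label{L}
\end{align}
The weight $z_s$ is strictly positive. At $m=0$ the integrals drop out and one is left with the formula of \cite{LM}.

\smallskip\noindent
{\it The entropy of a wave packet.}
Let $T_{00}$ be the energy density of a wave $\Phi$. The entropy of $\Phi$ in $B_R$ is
\[
S_\Phi(R)=\pi\int_{B_R}\frac{R^2-r^2}R\,T_{00}\,d\bx+\frac{\pi D}R\int_{B_R}\Phi^2\,d\bx+S^{\rm nl}_\Phi(R)\,,
\]
where $S^{\rm nl}_\Phi$ is given by the integrals in \eqref{M} and \eqref{L} (Theorem \ref{main}). This has the following consequences.
\begin{itemize}
\item We have $0\leq S^{\rm nl}_\Phi(R)\leq2\pi(4mR+3)\|\Phi\|^2$. So the local expression is a lower bound for the entropy, and the massive and massless Hamiltonians differ by a form that is bounded in the one-particle norm. We do not claim that this difference is pseudo-differential, as proposed in \cite{SW,Sa}.
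\item $M-M_0$ is positive, injective and compact on $L^2(B_R)$. Hence $M$ is not a multiplication operator, for any $m>0$ and on any partial wave. This settles the question raised in \cite{BCM}.
\item If $d\geq3$, then $M_0\leq M\leq R-r$, and the two bounds are the limits of $M$ as $m\to0$ and $m\to\infty$.
\end{itemize}

\smallskip\noindent
{\it Content of this paper.}
After two abstract lemmas, we realise each partial wave of $H(B_R)$ as a space of entire functions of the energy. We then construct the eigenfunctions and prove that they are complete. The same proof gives an identity for their Christoffel-Darboux kernel, from which we compute the derivative of the entropy with respect to the radius. Integrating this derivative gives \eqref{M} and \eqref{L}.

The tools are classical: spaces of entire functions \cite{dB}, isomonodromic deformations \cite{JMU}, Darboux transformations, and the scattering theory of finite rank perturbations \cite[Ch.~X]{Ka}. The link between Painlev\'e V and the massive interval is due to Casini and Huerta \cite{CH} and, for the eigenvectors, to \cite{ACHP,AF}.

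\section{Preliminaries on standard subspaces}
\subsection{Entropy in the spectral representation}
Scalar products are linear in the second variable. Let $H\subset\H$ be a factorial standard subspace with Tomita operator $S_H=J\Delta^{1/2}$. The entropy of $\Phi\in\H$ with respect to $H$ is the quadratic form of $iP_Hi\log\Delta$, where $P_H=(1+S_H)(1-\Delta)^{-1}$ is the cutting projection \cite{CLR,HLM}. Explicitly,
\begin{equation}\label{Sdef}
S_\Phi=\Big(\Phi,\frac{\log\Delta}{\Delta-1}\Phi\Big)-\Re\Big(\Phi,J\frac{\Delta^{1/2}\log\Delta}{\Delta-1}\Phi\Big)\,.
\end{equation}
It increases with $H$, and $S_\Phi=-(\Phi,\log\Delta\,\Phi)$ if $\Phi\in H$.

\begin{lemma}\label{ent}
Let $\Phi\mapsto\check\Phi$ be a unitary map from $\H$ onto $L^2(\RR;\ell^2)$ that turns $\log\Delta$ into multiplication by $-2\pi s$ and $J$ into $\check\Phi(s)\mapsto\overline{\check\Phi(-s)}$. Put
\[
\eta_s=2^{-1/2}\big(e^{\pi s/2}\check\Phi(s)-e^{-\pi s/2}\overline{\check\Phi(-s)}\big)\,.
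\]
Then
\[
S_\Phi=2\pi\int_0^\infty\frac{s\,|\eta_s|^2}{\sinh\pi s}\,ds\,,\qquad
|\eta_s|^2\leq\cosh\pi s\,\big(|\check\Phi(s)|^2+|\check\Phi(-s)|^2\big)\,.
\]
\end{lemma}
\begin{proof}
The right-hand side of \eqref{Sdef} is
\[
\int_\RR\frac{\pi s}{\sinh\pi s}\Big(e^{\pi s}|\check\Phi(s)|^2-\Re\,\check\Phi(s)\cdot\check\Phi(-s)\Big)ds\,.
\]
Add the contributions of $s$ and $-s$. The inequality is Cauchy-Schwarz.
\end{proof}

\subsection{A commutator lemma}
Set $\lambda(s)=\frac12(1+\tanh\pi s)$ and, for $h\in C_0^\infty(\RR)$,
\[
h^\sharp(s')=\PV\int\frac{h(s)}{\sinh\pi(s'-s)}\,ds\,.
\]
The function $h^\sharp(s)\cosh\pi s$ is bounded.

\begin{lemma}\label{comm}
Let $A$ be selfadjoint on a Hilbert space $\B$ and let $e\in\B$. Let $X_0,X_1$ be linear maps from the compactly supported functions in $L^2(\RR)$ to $\B$, bounded on $L^2(I)$ for every bounded interval $I$. Assume that
\begin{gather}
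\lambda(A)X_0h=X_0(\lambda h)\,,\qquad \lambda(A)X_1h=X_1(\lambda h)+e\int\frac{h(s)}{\cosh\pi s}\,ds\,,\label{c1}\\
\lim_{\tau\to\pm\infty}\big\|(X_1\mp iX_0)(e^{-i\tau\lambda}h)\big\|=0\,.\label{c2}
\end{gather}
Then, for $h\in C_0^\infty(\RR)$,
\[
X_0h=2\cosh(\pi A)\,h(A)e\,,\qquad X_1h=2\cosh(\pi A)\,h^\sharp(A)e\,.
\]
\end{lemma}
\begin{proof}
Put $x(\tau)=e^{i\tau\lambda(A)}X_1(e^{-i\tau\lambda}h)$. The first relation in \eqref{c1} and \eqref{c2} give $x(\pm\infty)=\pm iX_0h$. The second relation in \eqref{c1} gives
\[
x'(\tau)=i\int\frac{h(s)}{\cosh\pi s}\,e^{i\tau(\lambda(A)-\lambda(s))}e\,ds\,,
\]
which decreases rapidly in $\tau$. We integrate over the two half-lines, using $i\int_{\RR_\pm}e^{i\tau y}d\tau=i\pi\delta(y)\mp\PV y^{-1}$ and
\[
\lambda'(s)=\frac{\pi}{2\cosh^2\pi s}\,,\qquad\lambda(s')-\lambda(s)=\frac{\sinh\pi(s'-s)}{2\cosh\pi s\cosh\pi s'}\,.
\]
The result is $iX_0h\mp X_1h=2\cosh(\pi A)\big(ih(A)\mp h^\sharp(A)\big)e$.
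\end{proof}

\section{Partial waves and entire functions}
Let $\T$ be the space of Klein-Gordon waves $\Phi=\langle f,g\rangle$ with real Schwartz Cauchy data. With $\mu=(m^2-\nabla^2)^{1/2}$, the one-particle space $\H$ is the completion of $\T$, with
\[
\|\Phi\|^2=\tfrac12(f,\mu f)+\tfrac12(g,\mu^{-1}g)\,,\qquad\imath\langle f,g\rangle=\langle\mu^{-1}g,-\mu f\rangle\,.
\]
The closure $H(B_t)$ of the waves with data in $C_0^\infty(B_t)$ is standard and factorial \cite{Ar,FG}. We write $\Delta_t$, $J_t$, $S_\Phi(t)$ for its modular objects and entropy, and $T_{00}=\frac12(g^2+|\nabla f|^2+m^2f^2)$.

The entropy of the half-space $x_1>-t$ is $2\pi\int_{x_1>-t}(x_1+t)T_{00}\,d\bx$ \cite{CLR}. By monotonicity, $S_\Phi(t)$ is therefore finite, increasing in $t$, and continuous in $\Phi\in\T$ for the Schwartz topology. A dilation carries the pair $(m,R)$ to $(1,mR)$. So we take $m=1$, except where $m$ is displayed.

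Let $Y$ run through an orthonormal basis of $L^2(S^{d-1})$ made of real spherical harmonics. If $d=1$, these are the even and odd functions on two points, with $\ell=0,1$. Put
\[
\tilde f_Y(p)=\int f(\bx)\,Y(\bx/r)\,r^{1-d/2}\,p^{-\nu}J_\nu(pr)\,d\bx\,.
\]
The unitary Fourier transform of $f$ is $\sum_Y(-ip)^\ell\tilde f_Y(p)Y({\bf p}/p)$, with $p=|{\bf p}|$. For real $E$ with $|E|>1$ we set
\[
p=\sqrt{E^2-1}\,,\qquad w(E)=p^{2\nu}\,,\qquad\Phi_Y(E)=\tilde g_Y(p)+iE\tilde f_Y(p)\,.
\]
Since $Ew\,dE=p^{2\nu+1}dp$, the map $\Phi\mapsto(\Phi_Y/\sqrt2)_Y$ is unitary from $\H$ onto the direct sum of the spaces $\H_\nu=L^2((1,\infty),w\,dE)$. It decomposes $H(B_t)$ as a direct sum too.

Let $\D_t$ be the space of Fourier transforms of complex functions in $C_0^\infty(-t,t)$. Let $\B_t$ be the space of Fourier transforms of the elements of the Sobolev space $H^\nu(\RR)$ with support in $[-t,t]$.

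\begin{lemma}\label{PW}
On $\H_\nu$, the Tomita operator of $H(B_t)$ has domain $\B_t$, has $\D_t$ as a core, and sends $G(E)$ to $\overline{G(-E)}$. Its graph scalar product is
\[
\langle G,G'\rangle=\int_{|E|>1}\bar GG'w\,dE\,,\qquad\text{and}\qquad\langle G,(1+\Delta_t)^{-1}G'\rangle=\int_1^\infty\bar GG'w\,dE\,.
\]
Point evaluations on $\B_t$ are bounded, locally uniformly in the point.
\end{lemma}
\begin{proof}
Every entire function of $E$ is uniquely of the form $G_0(p^2)+iEG_1(p^2)$ with $G_0,G_1$ entire. For complex $E$, the numbers $|\Im p|$ and $|\Im E|$ differ by at most $1$. By the Paley-Wiener theorems in $\RR$ and $\RR^d$, the $\Phi_Y$ with data in $C_0^\infty(B_t)$ are thus exactly the $G\in\D_t$ with $G(-E)=\overline{G(E)}$. This gives the core, the action and the two scalar products.

For the Sobolev norm, restriction from $\B_t$ to $C(K)$ is compact for every compact $K\subset\mathbb C$. A non-zero entire function cannot vanish on $|E|>2$. So the graph norm is equivalent to the Sobolev norm. Finally, $\D_t$ is dense in $\B_t$ by dilation and mollification.
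\end{proof}

\section{Massive Hamiltonian}
\subsection{The Painlev\'e function}
\begin{lemma}\label{pain}
Let $\nu\geq\frac12$ and $s\in\RR$. Equation \eqref{P} has exactly one solution $\th_s:(0,\infty)\to(-\frac\pi2,\frac\pi2)$ that tends to zero at both ends. It is odd and increasing in $s$, and it depends continuously on $s$ together with its $t$-derivatives. If $s>0$, then
\begin{equation}\label{zb}
0<z_s(t)<\min(1,s,s/t)\,.
\end{equation}
Uniformly for bounded $s$, we have
\begin{gather}
|\th|+t|\dot\th|+t^2|\ddot\th|\leq C|s|\,t^{3/4}\quad\text{for bounded }t\,,\label{at0}\\
U=O(t^{-3})\,,\quad\dot\th=O(t^{-2})\quad\text{as }t\to\infty\,.\label{atinf}
\end{gather}
\end{lemma}
\begin{proof}
In terms of $\psi=\operatorname{artanh}z$, the equation is
\[
\ddot\psi+\dot\psi/t=\big(\dot\psi^2+4+4\nu^2t^{-2}\cosh^4\psi\big)\tanh\psi-4s/t\,.
\]
The right-hand side is strictly increasing in $\psi$ and decreasing in $s$. The maximum principle gives uniqueness, oddness and monotonicity, and $\th_0=0$.

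Let $s>0$. Then $0$ is a subsolution of \eqref{P}. The constant $\th_*\in(0,\frac\pi2)$ with $2\nu\sin\th_*=s\cos^2\th_*$ is a supersolution, by the inequality between arithmetic and geometric means. Hence there is a solution on $[1/k,k]$ with zero boundary values and $0\leq\th\leq\th_*$. It satisfies
\[
(t\partial_t)^2\th\geq(1+ct^2)\th-4st\,,
\]
with $c>0$ uniform for bounded $s$. For large $C$, the functions $Cst^{3/4}$ and $Cs/t$ satisfy the reverse inequality. So $\th\leq Cs\min(t^{3/4},t^{-1})$. A subsequence $k\to\infty$ gives $\th_s$, with the same bounds.

Now \eqref{P} shows that $(t\partial_t)^2\th=O(st^{3/4})$ for bounded $t$, and \eqref{at0} follows by interpolation. At infinity, $y=\th-s/t$ is bounded and satisfies $\ddot y+\dot y/t-4y=O(t^{-3})$. Comparison and interpolation give $y,\dot y=O(t^{-3})$, hence \eqref{atinf}. Continuity in $s$ follows from uniqueness and the uniform bounds.

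A zero of $\th$ would be a minimum with $\ddot\th=-4s/t<0$, so $z>0$. Also $z\leq\sin\th_*<\min(1,s)$. On $t>s$, the function $\arcsin(s/t)$ solves \eqref{P} if $\nu=\frac12$ and is a supersolution if $\nu>\frac12$. The corresponding $\psi$ is infinite at $t=s$. The strong maximum principle gives $z<s/t$.
\end{proof}

\subsection{The eigenfunctions}
By Lemma \ref{pain}, locally uniformly in $E$,
\[
V=\frac{\nu^2-\frac14}{t^2}+\frac{2sE}t+O(t^{-1/2})\quad(t\to0)\,,\qquad V=1-E^2+O(t^{-2})\quad(t\to\infty)\,.
\]
So \eqref{rad} and \eqref{norm} define $F$ through a Volterra equation, and $F=N_st^{\nu+1/2}(1+O(t))$, with the corresponding expansion for $\dot F$. We introduce a signed weight on $|E|>1$ and an entire kernel:
\[
\omega_s(E)=\sgn(E)\,e^{-\pi s\sgn E}\,w(E)\,,\qquad k_s(E,\zeta)=\frac{F_s(E)\dot F_s(\zeta)-\dot F_s(E)F_s(\zeta)}{E-\zeta}\,.
\]

\begin{proposition}\label{eig}
For $\nu\geq\frac12$ the following hold.
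\begin{itemize}
\item[$(i)$] $F$ and $\dot F$ are entire in $E$, real for real $E$, and continuous in $(s,E,t)$. Moreover $F_{-s}(-E)=F_s(E)$, $F_0=\sqrt t\,p^{-\nu}J_\nu(pt)$, and $F_s-F_0=O(s)$ locally uniformly in $E$ and $t>0$. We have
\begin{equation}\label{CD}
\partial_tk_s(E,\zeta)=(E+\zeta-2U_s)F_s(E)F_s(\zeta)\,.
\end{equation}
\item[$(ii)$] For fixed $t$ and uniformly for bounded $s$, we have $|F|+|\dot F|\leq C(1+|E|)^Ce^{t|\Im E|}$. As $E\to\pm\infty$,
\[
(F,\dot F/E)=|E|^{-\nu-1/2}\Big(\Re\big[c_\pm(s)\,e^{i(tE-s\log|E|)}(1,i)\big]+O(1/E)\Big)\,,
\]
with $c_\pm$ continuous.
\item[$(iii)$] For $G\in\D_t$ and $\zeta\in\mathbb C$,
\[
\int_{|E|>1}GF_s\,\omega_s\,dE=0\,,\qquad\int_{|E|>1}G\,k_s(\cdot,\zeta)\,\omega_s\,dE=2G(\zeta)\,.
\]
\end{itemize}
\end{proposition}
\begin{proof}
Part $(i)$ follows from the Volterra equation and \eqref{at0}. Formula \eqref{CD} holds because $V+E^2-2EU$ does not depend on $E$.

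\smallskip\noindent{\it The equation in $E$.}
Put $a=t(E-z)$ and
\[
\cL=(E^2-1)\partial_E-a\,\partial_t+\tfrac12\dot a\,.
\]
By Identity \ref{lax}, $\cL$ maps solutions of \eqref{rad} to solutions. The solution $\cL F+\nu EF$ is $o(t^{\nu+1/2})$ as $t\to0$, so it vanishes. Differentiating in $t$, we get
\begin{equation}\label{sys}
(E^2-1)\,\partial_E\binom F{\dot F}=\left(\begin{bmatrix}-\frac12\dot a&a\\ aV-\frac12\ddot a&\frac12\dot a\end{bmatrix}-\nu E\right)\binom F{\dot F}\,.
\end{equation}
For the vector $(F,\dot F/E)$ and the variable $\xi=tE$, the matrix of this system is
\[
\Big(1-\frac s\xi\Big)\begin{bmatrix}0&1\\-1&0\end{bmatrix}+\frac1\xi\begin{bmatrix}-\nu-\frac12&tU\\ tU&-\nu-\frac12\end{bmatrix}+O(\xi^{-2})\,.
\]
By \eqref{at0}, the remainder is uniform for bounded $s$ and $t$, including $t\to0$. A change of basis $1+O(1/\xi)$ removes the terms $tU/\xi$, and what remains is an integrable perturbation of a diagonalisable system. So, as usual at an irregular singular point \cite{Wa}, in each closed quadrant there is a basis of solutions
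\begin{equation}\label{basis}
\xi^{-\nu-1/2}e^{\pm i(\xi-s\log\xi)}\big((1,\pm i)+O(1/\xi)\big)\,,
\end{equation}
with the same uniformity. This proves $(ii)$.

\smallskip\noindent{\it The Jost function.}
Let $\Omega$ be the complex plane cut along $(-\infty,-1]$ and $[1,\infty)$, and let $\kappa=\sqrt{1-E^2}$ with $\Re\kappa>0$. Equation \eqref{rad} has a solution $\Theta$, analytic in $\Omega$, with
\[
e^{\kappa t}\Theta=1+O(1/t)\,,\qquad\partial_t(e^{\kappa t}\Theta)=O(t^{-2})\qquad(t\to\infty)\,,
\]
locally uniformly in $\Omega$. It extends continuously to both sides of the cuts, away from $\pm1$, and $\Theta(\bar E)=\overline{\Theta(E)}$.

In $\cL\Theta$ the terms $\mp\kappa Et\,\Theta$ cancel. Since $tz\to s$ and $\dot a\to E$, comparison at $t=\infty$ gives $\cL\Theta=(E/2-s\kappa)\Theta$. The matrix in square brackets in \eqref{sys} has zero trace. So $W=\Theta\dot F-\dot\Theta F$ satisfies $(E^2-1)\partial_EW=(E/2-s\kappa-\nu E)W$, that is,
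\[
W=c_0\,\kappa^{1/2-\nu}e^{s\arcsin E}\,,\qquad c_0\in\RR\,.
\]
On the upper side of the cuts, $\Im(\bar\Theta\dot\Theta)=p\sgn E$. Therefore
\begin{equation}\label{jump}
\Im(\bar W\Theta)=p\sgn(E)\,F\,,\qquad|W|^2=c_0^2\,p^{1-2\nu}e^{\pi s\sgn E}\,.
\end{equation}
In particular $c_0\neq0$.

Put $Q=2\Theta/W$. Then $Q\dot F-\dot QF=2$ and $\cL Q=\nu EQ$, so $\kappa^{-2\nu}(Q,\dot Q)$ solves \eqref{sys}. For $E$ large on the positive imaginary axis, $\Re V>0$ on $[t,\infty)$, and hence $\Re(\bar\Theta\dot\Theta)<0$ at $t$. A solution containing the growing term of \eqref{basis} would have the opposite sign. So in the closed upper half-plane $\kappa^{-2\nu}(Q,\dot Q/E)$ is a multiple of the decaying solution \eqref{basis}. By conjugation,
\begin{equation}\label{Qb}
|Q|+|\dot Q|\leq C|E|^Ce^{-t|\Im E|}\qquad\text{for large }|E|\,.
\end{equation}

\smallskip\noindent{\it The constant $c_0$.}
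As $E\to+\infty$ we have $\dot\Theta\sim iE\Theta$, so $|\Theta|\to1$. By \eqref{jump}, for every $t$,
\[
\lim_{E\to+\infty}E^{\nu+1/2}\,|(F,\dot F/E)|=|c_0|\,e^{\pi s/2}\,.
\]
Now let $t\to0$ with $\xi=tE$ fixed. By \eqref{at0}, the rescaled equation \eqref{rad} converges to the Coulomb equation
\[
\phi''+\big(1-2s/\xi-(\nu^2-\tfrac14)/\xi^2\big)\phi=0\,,
\]
and $E^{\nu+1/2}(F,\dot F/E)\to N_s(\phi,\phi')$, where $\phi\sim\xi^{\nu+1/2}$ at the origin. The amplitude of $\phi$ at infinity is \cite[\S33.2]{DLMF}
\[
\frac{\Gamma(2\nu+1)\,e^{\pi s/2}}{2^{\nu-1/2}|\Gamma(\nu+\frac12+is)|}=\sqrt{2/\pi}\;\frac{e^{\pi s/2}}{N_s}\,.
\]
The uniformity in \eqref{basis} allows us to exchange the two limits, so $c_0^2=2/\pi$. Then \eqref{jump} gives
\begin{equation}\label{Qj}
Q(E+i0)-Q(E-i0)=2\pi i\,F\omega_s\,,
\end{equation}
and the same relation between $\dot Q$ and $\dot F$.

\smallskip\noindent{\it Proof of $(iii)$.}
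By \eqref{erm}, the system satisfied by $(Q,\dot Q)$ has regular singular points at $\pm1$, with exponents $0$ and $\nu$. So $(Q,\dot Q)$ has a limit at $\pm1$, approached at the rate $O(|E\mp1|^{1/4})$. The limit lies in the kernel of the residue matrix:
\begin{equation}\label{ker}
a\dot Q=(\tfrac12\dot a-\nu E)Q\qquad\text{at }E=\pm1\,.
\end{equation}
For $G\in\D_t$ and $\zeta\in\Omega$, Cauchy's formula with \eqref{Qb} and \eqref{Qj} gives
\[
G(\zeta)Q(\zeta)=\int\frac{GF\omega_s}{E-\zeta}\,dE\,,\qquad G(\zeta)\dot Q(\zeta)=\int\frac{G\dot F\omega_s}{E-\zeta}\,dE\,.
\]
Replacing $G$ by $(E-\zeta)G$ gives the first relation in $(iii)$. The second follows from $Q\dot F-\dot QF=2$, and extends to all $\zeta$ by continuity.
\end{proof}

\subsection{The two lowest partial waves}
Let $\nu=-\frac12$ or $\nu=0$, and put $n=\nu+1$. We mark with $+$ the objects of order $n$ constructed above, and set
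\[
\alpha=-\frac{\dot z^++2nz^+/t}{2(1-(z^+)^2)}\,,\qquad\rho=\sqrt{1+\alpha^2}\,,\qquad\beta=\alpha(E+z^+)+\frac{1-2n}{2t}\,.
\]
We then define $U=s/t-z$ and $k_s$ as before, with
\begin{equation}\label{low}
F=\frac{\dot F^+-\beta F^+}\rho\,,\qquad z=z^++\frac{\dot\alpha}{\rho^2}\,.
\end{equation}
For $d=1$, the function $-\alpha$ of the variable $2t$ solves the Painlev\'e equation used in \cite{AF}.

\begin{proposition}\label{lowp}
Proposition \ref{eig} also holds for $\nu=-\frac12$ and $\nu=0$. For every $\nu$, the function $z_s$ is odd in $s$, and
\begin{equation}\label{zb2}
0<t\,z_s(t)\leq\min(2s,\,8t+2)\qquad(s>0)\,.
\end{equation}
\end{proposition}
\begin{proof}
At $E=\pm1$ one has $\beta=(\frac12\dot a^+-nE)/a^+$, and \eqref{erm} becomes $\dot\beta+\beta^2=V^+$. Comparing the coefficients of $E^2$, we conclude that
\[
V^+-\dot\beta-\beta^2=-\rho^2(E^2-1)\,.
\]
The coefficient of $E$ in this identity gives
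\begin{equation}\label{al}
\dot\alpha=2s/t-2z^+\rho^2+(2n-1)\alpha/t\,.
\end{equation}
With $\beta_1=\beta+\dot\rho/\rho$, it also follows that
\[
\dot F=-\rho(E^2-1)F^+-\beta_1F\,,\qquad\ddot F=\big(\beta_1^2-\dot\beta_1-\rho^2(E^2-1)\big)F\,.
\]
By \eqref{al}, the last bracket is $-E^2+2EU$ plus a term independent of $E$. This gives \eqref{CD}. Since $\alpha$ is odd in $s$ and $\alpha=O(s)$, the rest of $(i)$ follows from $(i)$ for $F^+$ and the recurrence for Bessel functions. Inserting $(ii)$ for $F^+$ in the formulas for $F$ and $\dot F$ gives $(ii)$.

For $(iii)$, put
\[
Q=\frac{\dot Q^+-\beta Q^+}{\rho\,(E^2-1)}\,,\qquad\text{so that}\qquad\dot Q=-\rho Q^+-\beta_1Q\,.
\]
Then $Q\dot F-\dot QF=2$, and \eqref{Qb} and \eqref{Qj} hold. By \eqref{ker}, both $Q$ and $\dot Q$ are $O(|E\mp1|^{-3/4})$ near $\pm1$. So Cauchy's formula applies as before.

If $\nu\geq\frac12$, \eqref{zb2} follows from \eqref{zb}. Let $\nu\leq0$ and $s>0$. At a zero of $\alpha$ we have $\dot\alpha=2U^+>0$. So if $\alpha\geq0$ at some point, then $\alpha\geq0$ from there on. Then $t^{2n}z^+$, and hence $tz^+$, is eventually non-increasing, which contradicts $s>tz^+\to s$. Thus $\alpha<0$.

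By \eqref{al},
\[
t\rho^2(z+z^+)=2s+(2n-1)\alpha\,.
\]
Hence $tz<2s/\rho^2$, and $tz\to s$ at infinity. Differentiating this relation, with $\dot\alpha=\rho^2(z-z^+)$ and the definition of $\alpha$, gives
\[
\dot z=2\alpha(1-z^2)+2\nu z/t\,.
\]
At a zero of $z$ we would have $\dot z<0$, and $z$ would stay negative. So $z>0$.

If $\nu=0$, the constant $1$ solves the last equation and $z\to0$, so $z<1$. Let $\nu=-\frac12$ and fix $t_0$. If $\rho(t_0)^2\geq s/4t_0$, then $z(t_0)\leq8$. Otherwise \eqref{al} shows that on $[t_0,2t_0]$ the function $|\alpha|$ decreases and $\dot\alpha\geq s/2t_0$. Then $|\alpha(t_0)|\geq s/2$, and $t_0z(t_0)\leq2s/(1+s^2/4)\leq2$.
\end{proof}

\subsection{The modular group}
\begin{theorem}\label{spec}
Let $d\geq1$ and $t>0$. The map defined on $\T$ by
\[
\check\Phi_Y(s)=\frac{e^{-\pi s/2}}{\sqrt2}\int_1^\infty F_s(E,t)\,\Phi_Y(E)\,w(E)\,dE
\]
extends to a unitary from $\H$ onto $\bigoplus_YL^2(\RR)$. It turns $\log\Delta_t$ into multiplication by $-2\pi s$ and $J_t$ into $\check\Phi(s)\mapsto\overline{\check\Phi(-s)}$. Moreover, for real $E,\zeta$ and $h\in C_0^\infty(\RR)$,
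\begin{equation}\label{hil}
\int h(s)\,k_s(E,\zeta)\,ds=\int h^\sharp(s)\,F_s(E)F_s(\zeta)\,ds\,.
\end{equation}
The right-hand side converges absolutely, with a bound that is locally uniform in $E$ and $\zeta$.
\end{theorem}
\begin{proof}
We work on one partial wave. Let $A=-\frac1{2\pi}\log\Delta_t$, acting on $\B_t$, so that $\lambda(A)=(1+\Delta_t)^{-1}$. Fix $\zeta\in\RR$, and let $e_\zeta\in\B_t$ represent evaluation at $\zeta$. For $h\in L^2(I)$, with $I$ bounded, put
\[
Xh=\int h(s)F_s\,ds\,,\qquad X_0h=X\big(hF_\bullet(\zeta)\big)\,,\qquad X_1h=\int h(s)\,k_s(\cdot,\zeta)\,ds\,.
\]
We check the hypotheses of Lemma \ref{comm}, using Propositions \ref{eig} and \ref{lowp}.

By $(ii)$, these functions are Fourier transforms of distributions supported in $[-t,t]$, and
\[
k_s(E,\zeta)=-F_s(\zeta)\,\dot F_s(E)/E+O(|E|^{-\nu-3/2})\qquad(E\to\pm\infty)\,.
\]
So, as maps into $L^2(|E|>1,w\,dE)$, all three are Hilbert-Schmidt up to terms on $\pm E>2$ of the form
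\begin{equation}\label{terms}
|E|^{-\nu-1/2}e^{i\epsilon tE}\int b(s)h(s)\,e^{-i\epsilon s\log|E|}\,ds\,,\qquad\epsilon=\pm1\,,\quad b\in L^\infty(I)\,.
\end{equation}
These terms are bounded, by Plancherel's theorem in the variable $\log|E|$. Thus $X,X_0,X_1$ map $L^2(I)$ boundedly into $\B_t$.

For $G\in\D_t$, part $(iii)$ can be written as
\begin{align}
\int_1^\infty GF_sw\,dE&=\lambda(s)\int_{|E|>1}GF_sw\,dE\,,\label{weak}\\
\int_1^\infty G\,k_s(\cdot,\zeta)\,w\,dE&=\lambda(s)\int_{|E|>1}G\,k_s(\cdot,\zeta)\,w\,dE+\frac{G(\zeta)}{\cosh\pi s}\,.\nonumber
\end{align}
Integrating against $h$ and using Lemma \ref{PW}, we get \eqref{c1} with $e=e_\zeta$.

Now replace $h$ by $e^{-i\tau\lambda}h$ and let $\tau\to\pm\infty$. This function tends weakly to zero, so the Hilbert-Schmidt parts tend to zero in norm. So do the terms \eqref{terms} with $\epsilon\tau>0$. Indeed, since $\lambda'>0$, their phase has no stationary point; one integrates by parts when $bh$ is smooth with compact support, and approximates in general. The remaining terms have $\epsilon=\mp1$, and on them $\dot F/E=\mp iF$. This is \eqref{c2}.

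Lemma \ref{comm} now gives, for $\phi\in C_0^\infty(\RR)$ and real $E$,
\begin{equation}\label{kern}
\big(\phi(A)e_\zeta\big)(E)=\int\phi(s)\,\frac{F_s(E)F_s(\zeta)}{2\cosh\pi s}\,ds\,.
\end{equation}
Taking $E=\zeta$ identifies the spectral measure of $e_\zeta$. Hence \eqref{kern} holds for all bounded Borel $\phi$, and the integral of the absolute value is at most $\|\phi\|_\infty\|e_E\|\|e_\zeta\|$. The formula for $X_1$ in Lemma \ref{comm} is then \eqref{hil}.

For $G\in\D_t$ put $\check G(s)=e^{-\pi s/2}\int_1^\infty F_sGw\,dE$. By \eqref{kern} and \eqref{weak},
\[
\phi(A)G=X(e^{-\pi s/2}\phi\,\check G)\,,\qquad(G',\phi(A)G)_{\H_\nu}=\int\phi\,\overline{\check G'}\,\check G\,ds
\]
for $\phi\in C_0^\infty(\RR)$ and $G'\in\D_t$. So $G\mapsto\check G$ extends to an isometry from $\H_\nu$ to $L^2(\RR)$ that turns $A$ into $s$. Its adjoint is $h\mapsto X(e^{-\pi s/2}h)$ on $L^2(I)$. This shows that the integral formula for $\check G$ remains valid for every rapidly decreasing $G$.

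The orthogonal complement of the range is invariant under multiplications, so it is $L^2(\Sigma)$ for a Borel set $\Sigma$. By the formula for the adjoint, $F_s$ vanishes identically for almost every $s\in\Sigma$. But $F_s\neq0$ for every $s$, by $(iii)$. So $\Sigma$ is null and the isometry is onto.

Finally, \eqref{weak} and $F_{-s}(-E)=F_s(E)$ show that the Tomita operator sends $\check G(s)$ to $e^{\pi s}\overline{\check G(-s)}$. This gives $J_t$.
\end{proof}

\section{Entropy of a massive wave packet}
\subsection{The entropy formula}
Let $u=u^t_{Y,s}$ and $v=v^t_{Y,s}$ be the real distributions on $\RR^d$ that have only a $Y$-component, given by
\begin{equation}\label{uv}
F_s(E,t)=\tilde v_Y(p)+E\,\tilde u_Y(p)\,.
\end{equation}
By the Paley-Wiener theorem they are supported in $\bar B_t$. Lemma \ref{ent} and Theorem \ref{spec} give, for $\Phi=\langle f,g\rangle\in\T$,
\begin{gather}
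\eta_{Y,s}(t)=\frac12\int_{|E|>1}F_s\,\Phi_Y\sgn(E)\,w\,dE=(u^t_{Y,s},g)+i(v^t_{Y,s},f)\,,\label{eta}\\
S_\Phi(t)=2\pi\sum_Y\int_0^\infty\frac{s\,|\eta_{Y,s}(t)|^2}{\sinh\pi s}\,ds\,.\label{Ssp}
\end{gather}
To separate the local part of \eqref{Ssp}, we differentiate in the radius. Call $\Phi\in\T$ {\it elementary} if it has a single component $Y$ and its data have compactly supported Fourier transforms. The span of such waves is dense in $\T$.

\begin{proposition}\label{der}
If $\Phi$ is elementary, then $S_\Phi(t)$ is locally absolutely continuous in $t>0$, and
\begin{equation}\label{Sdot}
\dot S_\Phi=2\pi\int_{B_t}T_{00}\,d\bx+\frac{\pi D}t\int_{\partial B_t}f^2-2\pi\int_0^\infty\frac{U_s\,|\eta_s|^2}{\sinh\pi s}\,ds\,.
\end{equation}
\end{proposition}
\begin{proof}
Put $\varphi=\Phi_Y$. Then $iE\varphi$ corresponds to the wave $\partial_0\Phi$. Let $\eta_s[\psi]$ be the integral in \eqref{eta} with $\psi$ in place of $\Phi_Y$, and set
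\[
b_s[\psi]=\frac14\iint\overline{\varphi(E)}\,\psi(\zeta)\,k_s(E,\zeta)\sgn(E\zeta)\,w(E)w(\zeta)\,dE\,d\zeta\,.
\]
For $\psi=\varphi$ or $\psi=E\varphi$, equations \eqref{hil} and \eqref{CD} give
\begin{gather}
\int h\,b_s[\psi]\,ds=\int h^\sharp\,\bar\eta_s\,\eta_s[\psi]\,ds\,,\label{b1}\\
\dot b_s[\psi]=\overline{\eta_s[E\varphi]}\,\eta_s[\psi]+\bar\eta_s\,\eta_s[E\psi]-2U_s\,\bar\eta_s\,\eta_s[\psi]\,.\label{b2}
\end{gather}

The function $|\eta_s|^2$ is even in $s$, and $j_s=\Re\,\bar\eta_s\eta_s[E\varphi]$ is odd. By Proposition \ref{eig}$(i)$, $j_s=O(s)$ near $s=0$. By \eqref{zb2}, $|U_s|\leq|s|/t$. The entropies of $\Phi$ and $\partial_0\Phi$ are locally bounded in $t$. So \eqref{Ssp} shows that the integrals
\[
\int(1+|s|)e^{-\pi|s|}|\eta_s|^2ds\,,\qquad\int\frac{|j_s|+|U_s||\eta_s|^2}{|\sinh\pi s|}\,ds
\]
are locally bounded in $t>0$. These bounds justify the limits below by dominated convergence.

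We first compute $b_0[E\varphi]$. By Hankel inversion,
\[
\eta_0=i\,t^{(d-1)/2}\int_{S^{d-1}}f(t\,\cdot)\,Y\,.
\]
The same formula applies to $\partial_0\Phi$ and $\partial_0^2\Phi$. As $k_0\to0$ for $t\to0$, \eqref{b2} gives $b_0[E\varphi]=\int_{B_t}(g^2+f\mu^2f)\,d\bx$.

Let $\delta_\varepsilon$ be a smooth, even, compactly supported approximate identity. Take $h=\delta_\varepsilon$ and $\psi=E\varphi$ in \eqref{b1}. Since $|\delta_\varepsilon^\sharp(s)|\leq C/|\sinh\pi s|$, the real part converges to
\begin{equation}\label{j}
\int_\RR\frac{j_s}{\sinh\pi s}\,ds=\int_{B_t}(g^2+f\mu^2f)\,d\bx=2\int_{B_t}T_{00}\,d\bx-\int_{\partial B_t}f\,\partial_rf\,.
\end{equation}

Next take $\psi=\varphi$ and $h=\delta_\varepsilon*(\chi_n\sigma)$, with $\sigma$ and $\chi_n$ as in Identity \ref{conv}. Subtract \eqref{b1} at two radii $t_0<t_1$, and use $\dot b_s[\varphi]=2j_s-2U_s|\eta_s|^2$. Letting $\varepsilon\to0$ and then $n\to\infty$, we obtain
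\[
\left[\int_\RR\frac{2s\,|\eta_s|^2}{\sinh\pi s}\,ds-|\eta_0|^2\right]_{t_0}^{t_1}=2\int_{t_0}^{t_1}dt\int_\RR\frac{j_s-U_s|\eta_s|^2}{\sinh\pi s}\,ds\,.
\]
The bracket is $\frac2\pi S_\Phi(t)-\int_{\partial B_t}f^2$, and
\[
\partial_t\int_{\partial B_t}f^2=\frac{2D}t\int_{\partial B_t}f^2+2\int_{\partial B_t}f\,\partial_rf\,.
\]
Together with \eqref{j}, this gives \eqref{Sdot}.
\end{proof}

We now restore the mass. In \eqref{uv}, this means using $m^{-\nu-1/2}F_s(E/m,mt)$ and $p^2=E^2-m^2$.

\begin{theorem}\label{main}
Let $d\geq1$ and $m,R>0$. The entropy of $\Phi=\langle f,g\rangle\in\T$ in $B_R$ is
\begin{equation}\label{S}
S_\Phi(R)=\pi\int_{B_R}\frac{R^2-r^2}R\,T_{00}\,d\bx+\frac{\pi D}R\int_{B_R}f^2\,d\bx+S^{\rm nl}_\Phi(R)\,,
\end{equation}
where
\[
S^{\rm nl}_\Phi(R)=\frac{2\pi m}R\sum_Y\int_0^Rt\,dt\int_0^\infty\frac{z_s(mt)}{\sinh\pi s}\Big((u^t_{Y,s},g)^2+(v^t_{Y,s},f)^2\Big)ds\,.
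\]
We have $0\leq S^{\rm nl}_\Phi(R)\leq2\pi(4mR+3)\|\Phi\|^2$. If $d\geq3$, then $S^{\rm nl}_\Phi(R)\leq2\pi mR\,\|\Phi\|^2$.
\end{theorem}
\begin{proof}
By dilation we may take $m=1$. Since $\coth\pi s\leq1+1/\pi s$, \eqref{zb2} gives $tz_s\coth\pi s\leq8t+3$. If $d\geq3$, then every $\nu$ is at least $\frac12$, and \eqref{zb} gives $z_s\coth\pi s\leq2$. The bounds on $S^{\rm nl}_\Phi$ now follow from the inequality in Lemma \ref{ent}.

Let $\Phi$ be elementary. Insert $U_s=s/t-z_s$ in \eqref{Sdot} and use \eqref{Ssp}:
\[
\partial_t(tS_\Phi)=2\pi t\int_{B_t}T_{00}\,d\bx+\pi D\int_{\partial B_t}f^2+2\pi t\int_0^\infty\frac{z_s|\eta_s|^2}{\sinh\pi s}\,ds\,.
\]
By monotonicity, $tS_\Phi(t)\to0$ as $t\to0$. Integration over $(0,R)$ gives \eqref{S}. Every term of \eqref{S} is diagonal in $Y$ and continuous on $\T$, so the formula holds for all $\Phi\in\T$.
\end{proof}

\subsection{The generator of the modular group}
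For data in $C_0^\infty(B_R)$ we have $S_\Phi(R)=-(\Phi,\log\Delta_R\,\Phi)=\pi(g,Mg)-\pi(f,Lf)$. So Theorem \ref{main} contains the formula for the Hamiltonian.

\begin{theorem}\label{ML}
For all $d\geq1$ and $m>0$, the blocks of the modular Hamiltonian of $B_R$ are given by \eqref{M} and \eqref{L}.
\end{theorem}

Formula \eqref{S} shows that $S_{\langle0,g\rangle}(R)\leq C\|g\|_2^2$. By Fatou's lemma and continuity, \eqref{Ssp} and \eqref{S} extend to all $\langle0,g\rangle$ with $g\in L^2(\RR^d)$, where $\eta$ is defined as in Lemma \ref{ent}. The result depends only on the restriction of $g$ to $B_R$, and $M$ is a bounded operator on $L^2(B_R)$.

\begin{corollary}\label{nonloc}
For every $m>0$, the operator $M-M_0$ is positive, injective and compact on $L^2(B_R)$. Hence $M$ is not a multiplication operator on any partial wave. If $d\geq2$, its radial part depends on $\ell$.
\end{corollary}
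\begin{proof}
By Theorem \ref{main}, $0\leq M-M_0\leq(4mR+3)\,\chi\mu^{-1}\chi$, where $\chi$ is the characteristic function of $B_R$. The operator $\chi\mu^{-1}\chi$ is compact, and so is $M-M_0$.

Suppose $(g,(M-M_0)g)=0$. Since $z_s>0$, we have $\eta_{Y,s}(t)=0$ for almost all $s>0$ and $t<R$. By \eqref{Ssp}, the entropy in $B_t$ vanishes for almost all $t<R$. Then \eqref{S} forces $g=0$.

A non-zero compact operator is not a multiplication operator. Finally, the blocks of $M-M_0$ on the partial waves are non-zero, and by compactness their norms tend to zero as $\ell\to\infty$.
\end{proof}

\subsection{Small and large mass}
We use the following inequality from \cite{BDL}, in the form given in \cite{L}: $e^{-2t\tan(2\pi\alpha)\mu}\leq\Delta_t^{2\alpha}$ for $0<\alpha<\frac14$. After taking inverses, it reads
\begin{equation}\label{bdl}
\int e^{2\gamma s}\,|\check\Phi(s)|^2ds\leq\big\|e^{t\mu\tan\gamma}\,\Phi\big\|^2\,,\qquad0<\gamma<\pi/2\,.
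\end{equation}

\begin{theorem}
Let $d\geq3$. For every $\Phi\in\T$,
\begin{equation}\label{up}
S_\Phi(R)\leq2\pi\int_{B_R}(R-r)\,T_{00}\,d\bx+\pi D\int_{B_R}\frac{f^2}r\,d\bx\,.
\end{equation}
In particular $M_0\leq M\leq R-r$. Moreover, $M\to M_0$ in norm as $m\to0$, and $M\to R-r$ strongly as $m\to\infty$.
\end{theorem}
\begin{proof}
By Theorem \ref{main}, $S_\Phi(t)\to0$ as $t\to0$. By \eqref{zb}, $U_s>0$ for $s>0$. So integration of \eqref{Sdot} gives \eqref{up} for elementary waves, and then for all waves by continuity. Also $M-M_0\leq mR\,\chi|\nabla|^{-1}\chi$, which gives the limit $m\to0$.

For the other limit, we first claim that, for fixed $\nu$,
\begin{equation}\label{lim}
z_{s_k}(t_k)\to\min(1,\sigma)\qquad\text{if}\quad t_k\to\infty\,,\quad s_k>0\,,\quad s_k/t_k\to\sigma\,.
\end{equation}
Let $\sigma<1$. By \eqref{P} and \eqref{zb}, every subsequence of the translates $\th_{s_k}(t_k+\cdot)$ has a further subsequence converging to a solution of $\ddot\th=4\cos\th\,(\sin\th-\sigma)$ on $\RR$, with $0\leq\sin\th\leq\sigma$. This solution is concave and bounded. Hence it is constant, and $\sin\th=\sigma$. The case $\sigma\geq1$ follows by monotonicity in $s$.

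Since $0\leq R-r-M\leq R$, it suffices to show that $(g,(R-r-M)g)\to0$ for each elementary $\Phi=\langle0,g\rangle$. By \eqref{Sdot}, this quantity is $\int_0^RI_m(t)\,dt$, where
\[
I_m(t)=2m\int_0^\infty\frac{U_s(mt)\,|\eta_s(t)|^2}{\sinh\pi s}\,ds\,.
\]
As $0\leq mU_s(mt)\leq s/t$, we have $0\leq I_m(t)\leq S_\Phi(t)/\pi t\leq\|g\|_2^2$. So we only need to prove that $I_m(t)\to0$ for fixed $t$.

Let $\varepsilon>0$ and split the integral at $s=(1+\varepsilon)mt$. Below this point, $U_s(mt)\coth\pi s\leq2\varepsilon+o(1)$ uniformly; this follows from $U_s(mt)\leq s/mt$ for $s\leq1$, and from \eqref{lim} for $s\geq1$. By Lemma \ref{ent} and $2m\|\Phi\|^2\leq\|g\|_2^2$, this part is at most $(2\varepsilon+o(1))\|g\|_2^2$.

Above that point, use
\[
|\eta_s|^2\leq e^{\pi s}|\check\Phi(s)|^2+e^{-\pi s}|\check\Phi(-s)|^2\,.
\]
The second term contributes an amount that is exponentially small in $m$. So does the first, by \eqref{bdl} with $\tan\gamma<(1+\varepsilon)\gamma$, because $\mu\leq m+o(1)$ on the support of the Fourier transform of $g$. As $\varepsilon$ is arbitrary, $I_m(t)\to0$.
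\end{proof}

\subsection{Quantum Field Theory}
Let $\mathcal A(O_R)$ be the von Neumann algebra of the free scalar field of mass $m$ in the double cone over $B_R$.

\begin{corollary}
The vacuum modular group and conjugation of $\mathcal A(O_R)$ are the second quantisations of those in Theorem \ref{spec}. The relative entropy on $\mathcal A(O_R)$ between the coherent state of $\Phi\in\T$ and the vacuum is given by \eqref{S}.
\end{corollary}
\begin{proof}
The modular objects of $\mathcal A(O_R)$ are the second quantisations of those of $H(B_R)$, see \cite{FG}. The relative entropy of the coherent state is $S_\Phi(R)$ by \cite{CLR}.
\end{proof}

\section{Appendix. Two identities}
\begin{identity}\label{lax}
Let $\th$ solve \eqref{P}, let $V$ be as in \eqref{rad}, and put $a=t(E-z)$. Then
\begin{gather}
a^2V+\tfrac14\dot a^2-\tfrac12a\ddot a=\nu^2\qquad\text{at }E=\pm1\,,\label{erm}\\
(E^2-1)\,\partial_EV=2\dot aV+a\dot V-\tfrac12\dddot a\qquad\text{for all }E\,.\label{zc}
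\end{gather}
Consequently $\cL$ maps solutions of \eqref{rad} that are analytic in $E$ to solutions.
\end{identity}
\begin{proof}
At $E=1$ we have $\sqrt a=\sqrt{2t}\,\cos(\frac\pi4+\frac\th2)$. By \eqref{P},
\[
\frac{\partial_t^2\sqrt a}{\sqrt a}=-\frac1{4t^2}-\frac{\dot\th^2}4-\frac{1+z}{2\cos\th}\Big(\ddot\th+\frac{\dot\th}t\Big)=V-\frac{\nu^2}{a^2}\,,
\]
which is \eqref{erm}. The case $E=-1$ follows by changing the signs of $E$, $s$ and $\th$.

Both sides of \eqref{zc} are cubic polynomials in $E$. The coefficients of $E^3$ agree, and those of $E^2$ agree because $tU+tz=s$. At $E=\pm1$ both sides vanish, by the $t$-derivative of \eqref{erm}. This proves \eqref{zc}.

Finally, if $\ddot G=VG$, then $(\partial_t^2-V)\cL G$ is $G$ times the difference of the two sides of \eqref{zc}.
\end{proof}

\begin{identity}\label{conv}
Let $\sigma=\PV(\sinh\pi s)^{-1}$, so that $h^\sharp=\sigma*h$. Let $\chi_n(s)=\chi_1(s/n)$, where $\chi_1\in C_0^\infty(\RR)$ is even and equal to $1$ near $0$. Then $\sigma*(\chi_n\sigma)=\psi_n-\delta$, where $\psi_n$ is continuous,
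\[
|\psi_n(s)|\leq C(1+|s|)e^{-\pi|s|}\,,\qquad\psi_n(s)\to\frac{2s}{\sinh\pi s}\,.
\]
\end{identity}
\begin{proof}
The Fourier transforms of $\sigma$ and $2s/\sinh\pi s$ are $-i\tanh(y/2)$ and $1-\tanh^2(y/2)$. Hence $\sigma*\sigma=2s/\sinh\pi s-\delta$.

The function $(1-\chi_n)\sigma$ and its derivative are $O(e^{-\pi|s|})$ uniformly in $n$, and they vanish on any given compact set for large $n$. So the convolution of this function with $\sigma$ is $O((1+|s|)e^{-\pi|s|})$ uniformly in $n$, and tends to zero pointwise.
\end{proof}

\end{document}
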